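\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[linktocpage]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title{An almost linear lower bound for weak type constants of maximal operators over general convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\epsilon>0$ and every dimension $d\ge 2$, we construct a symmetric convex body in $\RR^d$ whose centered Hardy-Littlewood maximal operator has weak type $(1,1)$ constant at least
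$$ c_\epsilon\,\frac{d}{(\log d)^{2+\epsilon}}. $$
The bound $Cd\log d$ of Stein and Str\"omberg is therefore optimal up to a power of the logarithm. The body is defined by means of a Littlewood-Paley-Stein functional.\\
We also raise the known lower bound for the cube from $c\,d^{1/4}$ to $c\,d^{1/2}$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec1}

Let $K\subset\RR^d$ be a convex body which is symmetric about the origin, and let $|K|$ be its volume. The corresponding averages and the centered maximal operator are
$$ A_rf(z)=\frac{1}{|rK|}\int_{z+rK}f(y)\,dy,\qquad M_Kf=\sup_{r>0}A_r|f|. $$
We write $\Theta(K)$ for the best constant in the weak type inequality
\begin{equation}\label{weak}
\lambda\,|\{M_Kf>\lambda\}|\le\Theta(K)\,\|f\|_1,\qquad \lambda>0,
\end{equation}
and $\Theta_d$ for the supremum of $\Theta(K)$ over all such bodies in $\RR^d$. The Vitali covering lemma gives a bound which is exponential in $d$. In 1983, Stein and Str\"omberg \cite{SS} proved that
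\begin{equation}\label{SS}
\Theta_d\le C\,d\log d .
\end{equation}
The true growth of $\Theta_d$ has been an open problem since then. In particular, it was not known whether the power of $d$ in \eqref{SS} can be lowered.

We recall the results which bear directly on this problem, and refer to the survey \cite{DGM} for the rest of the subject. On $L^p$ with $p>\frac32$, the operator $M_K$ has a bound independent of $K$ and $d$, by Bourgain \cite{Bou86} and Carbery \cite{Car}. For the Euclidean ball, the weak type bound $Cd$ of \cite{SS} was recently improved to $C\sqrt d\log d$ by Spector and Stockdale \cite{SpSt}. Naor and Tao \cite{NT} extended \eqref{SS} to Ahlfors-David $d$-regular metric measure spaces and showed that it is sharp in that class, but their examples are not normed spaces. For norms, Aldaz \cite{Ald} was the first to show that $\Theta_d$ is unbounded. He did so for the cube $Q_d=[-\frac12,\frac12]^d$. Aubrun \cite{Aub} then obtained $\Theta(Q_d)\ge(\log d)^{1-o(1)}$, and Iakovlev and Str\"omberg \cite{IS} proved
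\begin{equation}\label{IS}
\Theta(Q_d)\ge c\,d^{1/4}.
\end{equation}
To our knowledge, no better lower bound has been obtained for any symmetric convex body.

\smallskip
We show that the power of $d$ in \eqref{SS} is the right one. For every $\epsilon>0$ and $d\ge2$,
\begin{equation}\label{main}
\Theta_d\ge c_\epsilon\,\frac{d}{(\log d)^{2+\epsilon}}.
\end{equation}
Thus $\Theta_d=d^{1+o(1)}$. We do not determine the logarithmic factor. For the cube, a part of the same proof gives
\begin{equation}\label{cube}
\Theta(Q_d)\ge c\sqrt d .
\end{equation}
Both estimates use only the radii $r\in[1,2]$.

\smallskip
The proof runs as follows. We test \eqref{weak} on a product of two periodic measures, with a body which is a product as well. The first measure is carried by $\ZZ^n$, with $n$ proportional to $d$. In a certain range of radii its averages become \emph{more} concentrated as $r$ increases, at a rate exponential in $n$. The second measure is random, and its averages spread out at exactly the opposite rate. The averages of the product then keep the same typical height, while they visit about $n$ disjoint sets. This would give a lower bound of order $n$ if each average were of constant order on the set which carries its mass. If its logarithm fluctuates by $w$, we only get $n/w$. For the cube this logarithm is a sum of $n$ independent variables, so that $w=\sqrt n$, and \eqref{cube} follows.

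To reach \eqref{main} we need a convex body on which the sums $\sum_ig(x_i)$ hardly fluctuate, simultaneously for a continuum of functions $g$, one for each radius. For this we use a device resembling the one behind the multiplicative Riesz inequality of Ouhabaz \cite{Ouh}. There, a quadratic quantity is written as the integral of a product along the heat flow. Opposite powers $\Delta^{\pm\epsilon}$ are placed on the two factors, and the result is bounded by a product of two Littlewood-Paley-Stein functionals. We do this for the pairing of $g$ with the empirical measure of the coordinates of $x$, with $F(\Delta)^{\pm1}$ in place of $\Delta^{\pm\epsilon}$ and $F$ rapidly decreasing. One functional depends only on $g$. The other depends only on $x$, and we put it in the \emph{definition} of the body. We need these functionals only on $L^2$, where Parseval's identity computes them, so the $L^p$ results of \cite{Ouh} are not used.

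The other ingredients have their own history. The integer lattice is the test measure in \cite{Ald} and \cite{Aub}. The behaviour of our random measures is the threshold phenomenon of Shannon's random coding. The gain from a union of product sets of equal measure is the familiar reason why the strong maximal operator is not of weak type $(1,1)$. Comparing a convex body with a product measure of maximal entropy is also a known method, see e.g. \cite{BH}.

\medskip
The body is constructed in Section \ref{sec2}. We prove \eqref{main} in Section \ref{sec3} and \eqref{cube} in Section \ref{sec4}. Section \ref{sec5} shows that, for radii in $[1,2]$, the exponent drops to $\frac12$ when the indicator function of $K$ is replaced by an exponential kernel. A standard Fourier estimate is proved in the Appendix.

\section{Littlewood-Paley-Stein functionals and convex bodies}\label{sec2}

In this section $J=(-\frac12,\frac12)$ and $V:J\to\RR$ is an even $C^2$ function such that
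\begin{equation}\label{hypV}
\inf_JV''>0,\qquad \lim_{y\to\pm1/2}V(y)=+\infty,\qquad \int_Je^{-V}dy=1 .
\end{equation}
We put $\varphi=e^{-V}$ on $J$ and $\varphi=0$ elsewhere, and we write $\varphi^{\otimes n}(x)=\prod_{i=1}^n\varphi(x_i)$. The number $\overline V=\int_JV\varphi\,dy$ is finite because $Ve^{-V}$ is bounded.

We regard $J$ as a subset of the circle $\TT=\RR/2\pi\ZZ$, which carries its normalized Lebesgue measure. Let $\nabla=\frac{d}{dy}$ and $\Delta=-\frac{d^2}{dy^2}$ on $\TT$, and let
$$ H(f)=\left(\int_0^\infty|\nabla e^{-t\Delta}f|^2\,dt\right)^{1/2} $$
be the Littlewood-Paley-Stein functional. For real $f\in L^2(\TT)$, Parseval's identity gives
\begin{equation}\label{parseval}
\|H(f)\|_2^2=\sum_{j\ge1}|\hat f(j)|^2 .
\end{equation}
We fix $\theta>0$ and $s>1$, and set
$$ F(z)=\exp\big(-\theta z^{\frac1{2s}}\big),\qquad F_j=F(j^2)=e^{-\theta j^{1/s}}\quad (j\ge1). $$
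To a point $x\in J^n$ we attach the even measure of total mass zero
$$ \eta_x=\frac12\sum_{i=1}^n(\delta_{x_i}+\delta_{-x_i})-n\varphi(y)\,dy . $$
Its Fourier coefficients are
$$ S_j(x)=\sum_{i=1}^n\cos(jx_i)-n\int_J\cos(jy)\varphi(y)\,dy,\qquad j\ge1, $$
and $|S_j|\le2n$. Hence $F(\Delta)\eta_x$ is a smooth function, and we may define
$$ \cH(x)=\|H(F(\Delta)\eta_x)\|_2=\Big(\sum_{j\ge1}F_j^2\,S_j(x)^2\Big)^{1/2}. $$
This single function of $x$ controls all sufficiently smooth sums over the coordinates. The argument resembles the proof of Theorem 3.1 in \cite{Ouh}.

\begin{lemma}\label{lem-mult}
Let $g$ be a real, even and smooth function on $\TT$ with $F(\Delta)^{-1}g\in L^2(\TT)$. Then for all $x\in J^n$,
$$ \Big|\sum_{i=1}^ng(x_i)-n\int_Jg\varphi\,dy\Big|\le2\,\cH(x)\,\|H(F(\Delta)^{-1}g)\|_2 . $$
\end{lemma}

\begin{proof}
Put $f_1=F(\Delta)\eta_x$ and $f_2=F(\Delta)^{-1}g$. The quantity to be estimated is $\int g\,d\eta_x=\int_\TT f_1f_2$. Since $f_1$ has mean zero, $e^{-t\Delta}f_1\to0$ in $L^2$ as $t\to\infty$. Therefore
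\begin{align*}
\int_\TT f_1f_2&=-\int_0^\infty\frac{d}{dt}\int_\TT e^{-t\Delta}f_1\cdot e^{-t\Delta}f_2\;dt\\
&=2\int_\TT\int_0^\infty\nabla e^{-t\Delta}f_1\cdot\nabla e^{-t\Delta}f_2\;dt .
\end{align*}
The inner integral is at most $H(f_1)H(f_2)$ in absolute value. We conclude by the Cauchy-Schwarz inequality on $\TT$.
\end{proof}

Under the density $\varphi^{\otimes n}$, the function $\cH$ is of order $\sqrt n$. The next theorem provides a convex body on most of which it is bounded by a power of $\log n$, and whose uniform distribution is still not too far from $\varphi^{\otimes n}$. A body is called \emph{unconditional} if it is invariant under all changes of sign of the coordinates.

\begin{theorem}\label{thm-body}
There are constants $\kappa>0$ and $C>0$, depending only on $V$, $\theta$ and $s$, with the following property. For every $n\ge2$ there is an unconditional convex body $K\subset J^n$ such that
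\begin{equation}\label{dom}
\frac{e^{\kappa\cH(x)}}{|K|}\le e^{w}\,\varphi^{\otimes n}(x)\quad\text{for all }x\in K,\qquad\text{where } w=C(\log n)^{1+s}.
\end{equation}
\end{theorem}

\begin{proof}
Set $S_0(x)=\sum_iV(x_i)-n\overline V$, so that
\begin{equation}\label{gibbs}
\varphi^{\otimes n}=e^{-n\overline V-S_0}\quad\text{on }J^n .
\end{equation}
Choose $\kappa\in(0,1]$ such that $\kappa\,(\sum_{j\ge1}j^4F_j^2)^{1/2}\le\inf V''$. If $\sum_{j\ge1}c_j^2\le1$, then the function $V(y)+\kappa\sum_jc_jF_j\cos(jy)$ has a non-negative second derivative on $J$. Hence
\begin{equation}\label{convex}
S_0+\kappa\sum_{j\ge1}c_jF_jS_j\quad\text{is convex on }J^n .
\end{equation}
Taking the supremum over $(c_j)$ shows that $S_0+\kappa\cH$ is convex. Let $C_0=1+(\sum_{j\ge1}F_j^2)^{1/2}$ and define
\begin{equation}\label{defK}
K=\{x\in J^n:\ S_0(x)+\kappa\,\cH(x)\le C_0+2\}.
\end{equation}
This set is convex and unconditional. It is compact because $S_0$ tends to $+\infty$ at the boundary of $J^n$. We claim that
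\begin{equation}\label{vol}
\log|K|\ge n\overline V-C(\log n)^{1+s}.
\end{equation}
The claim shows that $K$ has non-empty interior. It also gives \eqref{dom}, with a larger $C$, since $\varphi^{\otimes n}\ge e^{-n\overline V-C_0-2+\kappa\cH}$ on $K$ by \eqref{gibbs}.

We turn to \eqref{vol}. Let $m\ge1$ be the smallest integer such that $\sum_{j>m}F_j^2\le n^{-2}$. Since $\sum_{j>m}F_j^2\le F_m\sum_{j\ge1}F_j$, we have $m\le C(\log n)^s$. For $\zeta=(\zeta_0,\dots,\zeta_m)\in\RR^{m+1}$ put
$$ \Phi(x,\zeta)=S_0(x)-\zeta_0+\kappa\Big(\sum_{j=1}^mF_j^2\,(S_j(x)-\zeta_j)^2\Big)^{1/2} $$
and $K(\zeta)=\{x\in J^n:\Phi(x,\zeta)\le C_0\}$. As $\sum_{j>m}F_j^2S_j^2\le4$, we have $K(0)\subset K$.

By \eqref{convex}, $\Phi$ is a supremum of sums of a convex function of $x$ and a linear function of $\zeta$. So it is convex in the pair $(x,\zeta)$. The Brunn-Minkowski inequality then shows that
$$ G(\zeta)=\log|K(\zeta)|\in[-\infty,0] $$
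is concave. Let $X$ be a random vector with density $\varphi^{\otimes n}$ and let $S=(S_0,\dots,S_m)$. Then $\EE S(X)=0$, and Jensen's inequality gives
\begin{equation}\label{jensen}
\log|K|\ge G(0)\ge\EE\,G(S(X)).
\end{equation}

For $x\in J^n$, let $\cC(x)$ be the set of all $x'\in J^n$ such that $\lfloor S_j(x')\rfloor=\lfloor S_j(x)\rfloor$ for $0\le j\le m$. For such $x'$ we have $|S_j(x')-S_j(x)|\le1$. This has two consequences. The choice of $C_0$ gives $\cC(x)\subset K(S(x))$, and \eqref{gibbs} gives
$$ q(x):=\PP(X\in\cC(x))\le e^{-n\overline V-S_0(x)+1}\,|\cC(x)| . $$
Thus $G(S(x))\ge n\overline V+S_0(x)-1+\log q(x)$, and \eqref{jensen} yields
\begin{equation}\label{entropy}
\log|K|\ge n\overline V-1+\EE\log q(X).
\end{equation}
The number $-\EE\log q(X)$ is the Shannon entropy of the vector $(\lfloor S_j(X)\rfloor)_{0\le j\le m}$. It is at most the sum of the entropies of the $m+1$ coordinates. Since $\sum_{l\in\ZZ}\frac13(1+|l|)^{-2}\le1$, the entropy of an integer-valued variable $N$ is at most
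$$ \EE\log\big(3(1+|N|)^2\big)\le\log3+2\log(1+\EE|N|). $$
Here $\EE|S_j(X)|\le Cn$ for every $j\ge0$. Hence $-\EE\log q(X)\le Cm\log n$, and \eqref{vol} follows from \eqref{entropy}.
\end{proof}

\section{The ``almost'' linear lower bound}\label{sec3}

Let $\Theta_0(K)$ be the best constant in \eqref{weak} when the supremum defining $M_K$ is restricted to $1\le r\le2$. Clearly $\Theta_0(K)\le\Theta(K)$. Our main result is the following.

\begin{theorem}\label{thm-main}
Let $\epsilon>0$. There exists $c_\epsilon>0$ such that for every $d\ge2$ there is an unconditional convex body $B\subset\RR^d$ with
$$ \Theta_0(B)\ge c_\epsilon\,\frac{d}{(\log d)^{2+\epsilon}} . $$
\end{theorem}

\begin{remark}\label{rem-main}
1- The body $B$ is the product of a cube and a body of the form \eqref{defK}.\\
2- For every symmetric convex body $K\subset\RR^d$, the function $\sup_{1\le r\le2}\one_{rK}/|rK|$ has integral $1+d\log2$. Hence $\Theta_0(K)\le1+d\log2$. By the theorem, this elementary $L^1$ bound is nearly optimal even as a weak type bound.\\
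3- If $B\subset B'\subset(1+\frac1d)B$, then $\one_B/|B|\le e\,\one_{B'}/|B'|$, so that $\Theta_0(B')\ge\Theta_0(B)/e$. The lower bound therefore holds also for some smooth and strictly convex bodies.
\end{remark}

We first develop a general way of obtaining lower bounds from periodic measures. It is convenient to write the radius as $r=e^u$, with $0\le u\le\log2$.

By a \emph{periodic measure of density one} we mean a non-negative measure $\sigma$ on $\RR^n$ which is invariant under a lattice $L_1\ZZ\times\dots\times L_n\ZZ$, and whose mass on the box $\prod_i[0,L_i)$ equals the volume of this box. Its \emph{averages over $K$} are the periodic functions
$$ R_u(z)=\frac{\sigma(z+e^uK)}{|e^uK|}. $$
We treat them as random variables, with $z$ uniformly distributed in the box. If $\sigma$ is itself random, $z$ is taken independent of $\sigma$. Note that the averages of a product measure over a product body are the products of the averages of the factors.

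\begin{lemma}\label{lem-per}
Let $\sigma$ be a periodic measure of density one, possibly random, with averages $R_u$ over $K$. For every finite set $U\subset[0,\log2]$ and every $\lambda>0$,
$$ \lambda\,\PP\Big(\max_{u\in U}R_u\ge\lambda\Big)\le\Theta_0(K). $$
In particular $\Theta_0(K)\ge1$.
\end{lemma}

\begin{proof}
By conditioning we may assume that $\sigma$ is not random. Let $\sigma_T$ be its restriction to $[-T,T]^n$. We apply the weak type inequality to mollifications of $\sigma_T$. Their averages converge in $L^1$ to those of $\sigma_T$. Since $U$ is finite, we obtain
$$ \lambda'\,\Big|\Big\{\max_{u\in U}A_{e^u}\sigma_T>\lambda'\Big\}\Big|\le\Theta_0(K)\,\sigma([-T,T]^n),\qquad 0<\lambda'<\lambda . $$
We have $A_{e^u}\sigma_T=R_u$ on $[-T+T_0,T-T_0]^n$, where $T_0$ depends only on $K$. Divide by $(2T)^n$, let $T\to\infty$, and then let $\lambda'\to\lambda$. The last assertion is the case of Lebesgue measure.
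\end{proof}

In the next two statements, $[a,b]\subset[0,\log2]$ is an interval with $a<b$, and $D$ is a function such that
\begin{equation}\label{hypD}
D\in C^3([a,b]),\qquad D'>0\quad\text{and}\quad D''<0\quad\text{on }[a,b].
\end{equation}
All constants in these statements and in their proofs depend only on $D$, $a$ and $b$. We begin with a measure whose averages over a cube spread out at a prescribed rate.

\begin{lemma}\label{lem-comp}
Assume \eqref{hypD}. There are constants $c_0\in(0,1)$ and $C_1>0$ such that, for all integers $n\ge1$ and $k\ge C_1n$, there is a random periodic measure of density one on $\RR^k$ whose averages $R'_u$ over $Q_k$ satisfy
$$ \PP\big(R'_u\ge c_0\,e^{h(u)}\big)\ge c_0\,e^{-h(u)}\qquad\text{for all }u\in[a,b], $$
where $h(u)=n\,(D(b)-D(u))$.
\end{lemma}

\begin{proof}
The measure will be a product of independent blocks. A block has two parameters, a dimension $m\ge1$ and a number $v\in[0,\log2]$. Let $L=2e^v$. We choose $2^m$ independent uniform points in $[0,L)^m$, give the mass $e^{mv}$ to each of them, and extend periodically. This measure has density one.

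Let $0\le u\le\log2$. Since $e^u\le L$, the number $Z$ of atoms in $z+e^uQ_m$ is binomial with parameters $2^m$ and $(e^u/L)^m$. Its mean is $\tau=e^{m(u-v)}$, its variance is at most $\tau$, and the average of the measure over $z+e^uQ_m$ is $Z/\tau$. We claim that
\begin{equation}\label{block}
\PP\Big(\frac Z\tau\ge e^{m(v-u)_+-\gamma}\Big)\ge e^{-m(v-u)_+-\gamma},\qquad\text{where }\gamma=4e^{-m|u-v|/3}.
\end{equation}
If $u\le v$, then $\tau\le\gamma$ and $\PP(Z\ge1)\ge1-e^{-\tau}\ge\tau e^{-\tau}$, which gives \eqref{block}. If $u>v$, then $\tau>1$ and $\gamma=4\tau^{-1/3}$. The one-sided Chebyshev inequality gives
$$ \PP\Big(Z\ge\tau-\tfrac12\tau^{2/3}\Big)\ge\frac1{1+4\tau^{-1/3}}\ge e^{-\gamma}. $$
Since $1-\frac12\tau^{-1/3}\ge e^{-\gamma}$, we obtain \eqref{block} in this case too.

We now choose the parameters $(m_j,v_j)$ of the blocks. Let $m=\lceil\sqrt n\,\rceil$ and
$$ \omega(t)=\frac nm\,\big(D'(t)-D'(b)\big),\qquad t\in[a,b]. $$
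This function decreases strictly to $0$. Put $N=\lfloor\omega(a)+\frac12\rfloor$. For $1\le j\le N$, let $m_j=m$ and define $v_j\in[a,b]$ by $\omega(v_j)=j-\frac12$. We add one block with $m_0=\lceil nD'(b)\rceil$ and $v_0=b$. The total dimension is
$$ m_0+Nm\le nD'(a)+1+\frac m2\le C_1n,\qquad C_1=D'(a)+2 . $$
On the remaining coordinates of $\RR^k$ we put Lebesgue measure, whose averages equal $1$. By \eqref{block} and independence, it is enough to prove that for all $u\in[a,b]$,
\begin{equation}\label{two}
\sum_{j=0}^Ne^{-m_j|u-v_j|/3}\le C\qquad\text{and}\qquad\Big|\sum_{j=0}^Nm_j(v_j-u)_+-h(u)\Big|\le C .
\end{equation}

For $1\le j<N$ we have
$$ 1=\omega(v_{j+1})-\omega(v_j)\le\frac nm\,\|D''\|_\infty\,(v_j-v_{j+1}). $$
Since $m^2\ge n$, the points $mv_1,\dots,mv_N$ are at mutual distance at least $1/\|D''\|_\infty$. This gives the first estimate in \eqref{two}.

The number of indices $j\ge1$ with $v_j\ge t$ is $\lfloor\omega(t)+\frac12\rfloor$. Hence, with $\beta(y)=\lfloor y+\frac12\rfloor-y$,
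$$ \sum_{j=0}^Nm_j(v_j-u)_+-h(u)=\big(m_0-nD'(b)\big)(b-u)+m\int_u^b\beta(\omega(t))\,dt . $$
The first term on the right lies in $[0,1]$. The function $\beta$ is periodic with mean zero, so it has a bounded primitive $\beta_1$. An integration by parts gives
$$ \int_u^b\beta(\omega)\,dt=\left[\frac{\beta_1(\omega)}{\omega'}\right]_u^b+\int_u^b\beta_1(\omega)\,\frac{\omega''}{(\omega')^2}\,dt . $$
By \eqref{hypD}, $|\omega'|\ge cn/m$ and $|\omega''|\le Cn/m$. So this integral is at most $Cm/n$ in absolute value. As $m^2\le4n$, the second estimate in \eqref{two} follows.
\end{proof}

The following proposition is the common source of \eqref{main} and \eqref{cube}.

\begin{proposition}\label{prop-key}
Assume \eqref{hypD}. Let $K\subset\RR^n$ be a symmetric convex body, and let $R_u$ be the averages over $K$ of the counting measure of $\ZZ^n$. Suppose that for some $W\ge1$,
\begin{equation}\label{flat}
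\EE\Big[R_u\,\one_{\{|\log R_u-nD(u)|\le W\}}\Big]\ge\frac12\qquad\text{for all }u\in[a,b].
\end{equation}
Then $\Theta_0(K\times Q_k)\ge c\,n/W$ for every $k\ge C_1n$.
\end{proposition}

\begin{proof}
Let $T=2/D'(b)$. Consider the points $u_i=a+iT/n$, $i=0,1,\dots$, which lie in $[a,b]$. Their number $I$ is at least $n(b-a)/T$. Let $R'_u$ and $h$ be as in Lemma \ref{lem-comp}. Since $D'\ge D'(b)$, we have $h(u_i)-h(u_{i+1})\ge2$.

The probability space on which $R'_u$ is defined has no atoms. So we can choose events $\Omega_i$ of probability exactly $c_0e^{-h(u_i)}$ on which $R'_{u_i}\ge c_0e^{h(u_i)}$. We have $\sum_{i'<i}\PP(\Omega_{i'})\le\PP(\Omega_i)/(e^2-1)$. Therefore the events $\Omega'_i=\Omega_i\setminus\bigcup_{i'<i}\Omega_{i'}$ are pairwise disjoint and satisfy
$$ \PP(\Omega_i')\ge\frac{c_0}2\,e^{-h(u_i)}. $$

For $l\in\ZZ$ let $E_{i,l}=\{l\le\log R_{u_i}-nD(u_i)<l+1\}$. At most $4W$ of the intervals $[l,l+1)$ meet $[-W,W]$. Summing \eqref{flat} over the points $u_i$, we find one value of $l$ such that
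\begin{equation}\label{pigeon}
\sum_i\EE\big[R_{u_i}\one_{E_{i,l}}\big]\ge\frac I{8W}.
\end{equation}

Consider the product of the counting measure of $\ZZ^n$ with the measure of Lemma \ref{lem-comp}. Its averages over $K\times Q_k$ are $R_uR'_u$, and the two factors are independent. On the event $E_{i,l}\times\Omega'_i$ we have
$$ R_{u_i}R'_{u_i}\ge e^{nD(u_i)+l}\,c_0e^{h(u_i)}=c_0\,e^{nD(b)+l}=:\lambda . $$
The number $\lambda$ does not depend on $i$, and these events are pairwise disjoint. Moreover,
$$ \PP(E_{i,l})\ge e^{-nD(u_i)-l-1}\,\EE\big[R_{u_i}\one_{E_{i,l}}\big]. $$
Lemma \ref{lem-per} now gives
$$ \Theta_0(K\times Q_k)\ge\lambda\sum_i\PP(E_{i,l})\,\PP(\Omega'_i)\ge\frac{c_0^2}{2e}\sum_i\EE\big[R_{u_i}\one_{E_{i,l}}\big], $$
and we conclude by \eqref{pigeon}.
\end{proof}

To check \eqref{flat} we use the following observation. Since $K$ is symmetric,
\begin{equation}\label{density}
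R_u(z)=\frac1{|e^uK|}\sum_{l\in\ZZ^n}\one_{e^uK}(z+l).
\end{equation}
Thus $R_u$ is the density of $e^uY$ modulo $\ZZ^n$, where $Y$ is uniformly distributed in $K$. The left side of \eqref{flat} is therefore the probability that $|\log R_u(e^uY)-nD(u)|\le W$.

A function satisfying \eqref{hypD} already appears for $n=1$ and $K=Q_1$. We write $\rho_u^0$ for \eqref{density} in this case. Up to a null set, it equals $2e^{-u}$ on a subset of $[0,1)$ of measure $e^u-1$, and $e^{-u}$ on the rest. Hence
\begin{equation}\label{D0}
D_0(u):=\int_0^1\rho^0_u\log\rho^0_u\,dz=2\log2\,(1-e^{-u})-u .
\end{equation}
We have $D_0''<0$. We also have $D_0'>0$ on $[0,\frac14]$, because $2\log2>e^{1/4}$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix an integer $\alpha\ge1/\epsilon$ and let $s=1+\frac1\alpha$. For $\delta>0$ put
\begin{equation}\label{defV}
V(y)=\frac{\delta}{(1-4y^2)^{\alpha}}+c_\delta,\qquad y\in J,
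\end{equation}
where $c_\delta$ is chosen so that $\varphi=e^{-V}$ has integral $1$. We have $V''\ge8\alpha\delta$, so \eqref{hypV} holds. Extended by zero, $\varphi$ is smooth on $\RR$. Let
$$ \rho_u(z)=e^{-u}\sum_{l\in\ZZ}\varphi\big(e^{-u}(z+l)\big),\qquad D(u)=\int_0^1\rho_u\log\rho_u\,dz . $$
For $u>0$ the integer translates of $e^uJ$ cover $\RR$. Hence $\rho_u(z)$ is positive and smooth in $(u,z)$ for $u>0$, and $D$ is smooth there.

We first choose $\delta$ and $[a,b]$. As $\delta\to0$, the function $\varphi$ tends to $\one_J$ pointwise and boundedly. So $D(u)\to D_0(u)$ for each $u\in(0,\log2)$. Since $D_0$ is strictly increasing and strictly concave on $[0,\frac14]$, we can fix $\delta$ such that
$$ D(\tfrac16)-D(\tfrac1{12})>D(\tfrac14)-D(\tfrac16)>0 . $$
The mean value theorem gives $t_1<t_2$ in $(\frac1{12},\frac14)$ with $D'(t_1)>D'(t_2)>0$. We may replace $t_2$ by the first point after $t_1$ at which $D'$ takes the value $D'(t_2)$. Then $D'>0$ on $[t_1,t_2]$, and $D''<0$ at some interior point of this interval. Thus \eqref{hypD} holds on some interval $[a,b]\subset[\frac1{12},\frac14]$. From now on all constants depend only on $\alpha$.

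For $u\in[a,b]$ let
\begin{equation}\label{defl}
\ell_u(y)=\log\rho_u(e^uy).
\end{equation}
This function is even. If $X_1$ has density $\varphi$, then $e^uX_1$ has density $\rho_u$ modulo $1$. Hence $\int_J\ell_u\varphi\,dy=D(u)$. By Proposition \ref{prop-app} in the Appendix, there are $\theta>0$ and real even smooth functions $g_u$ on $\TT$ such that $g_u=\ell_u$ on $J$ and
$$ |\hat g_u(j)|\le Ce^{-2\theta|j|^{1/s}},\qquad u\in[a,b],\ j\in\ZZ . $$
We use these values of $\theta$ and $s$ in Section \ref{sec2}. By \eqref{parseval}, $\|H(F(\Delta)^{-1}g_u)\|_2$ is bounded uniformly in $u$. Put $\Pi_u(z)=\prod_{i=1}^n\rho_u(z_i)$. Lemma \ref{lem-mult} gives
\begin{equation}\label{pinned}
|\log\Pi_u(e^ux)-nD(u)|\le C\,\cH(x),\qquad x\in J^n,\ u\in[a,b].
\end{equation}

Let $n\ge2$, and let $K$, $\kappa$ and $w$ be given by Theorem \ref{thm-body}. Let $Y$ be uniformly distributed in $K$, let $R_u$ be as in \eqref{density}, and fix $u\in[a,b]$. We need three facts.

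First, integrating \eqref{dom} over $K$ gives $\EE e^{\kappa\cH(Y)}\le e^w$. Hence
$$ \PP\big(\kappa\cH(Y)>w+2\big)\le e^{-2}. $$
Second, \eqref{dom} gives $\one_K/|K|\le e^w\varphi^{\otimes n}$. After dilation and summation over $\ZZ^n$ this becomes
$$ R_u\le e^w\,\Pi_u . $$
Third, since $\Pi_u$ has integral $1$ over $[0,1)^n$,
$$ \PP\big(R_u(e^uY)<e^{-2}\,\Pi_u(e^uY)\big)=\int_{[0,1)^n}R_u\,\one_{\{R_u<e^{-2}\Pi_u\}}\,dz\le e^{-2}. $$
Together with \eqref{pinned}, these facts show that with probability at least $1-2e^{-2}>\frac12$,
$$ |\log R_u(e^uY)-nD(u)|\le\Big(1+\frac C\kappa\Big)(w+2). $$
So \eqref{flat} holds with $W=C(\log n)^{1+s}$. By Proposition \ref{prop-key},
$$ \Theta_0(K\times Q_k)\ge c\,\frac n{(\log n)^{2+1/\alpha}}\qquad\text{for all }k\ge C_1n . $$
If $d\ge2(1+C_1)$, we take $n=\lfloor d/(1+C_1)\rfloor$, $k=d-n$ and $B=K\times Q_k$. This body is unconditional and satisfies the required estimate. For the finitely many remaining values of $d$ we take $B=Q_d$ and use $\Theta_0(B)\ge1$.
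\end{proof}

\section{The case of the cube}\label{sec4}

A product of two cubes is a cube, so Proposition \ref{prop-key} can be applied without the construction of Section \ref{sec2}. This improves the estimate \eqref{IS} of \cite{IS}.

\begin{theorem}\label{thm-cube}
There is an absolute constant $c>0$ such that $\Theta_0(Q_d)\ge c\sqrt d$ for all $d\ge1$.
\end{theorem}

\begin{proof}
The function $D_0$ in \eqref{D0} satisfies \eqref{hypD} on $[\frac18,\frac14]$. Let $K=Q_n$ and let $Y$ be uniformly distributed in $K$. Then
$$ \log R_u(e^uY)=\sum_{i=1}^n\log\rho_u^0(e^uY_i). $$
The terms are independent and have mean $D_0(u)$. Almost surely they take only the values $-u$ and $\log2-u$, so each has variance at most $\frac14$. By Chebyshev's inequality, \eqref{flat} holds with $W=\sqrt n$. Hence $\Theta_0(Q_{n+k})\ge c\sqrt n$ for all $k\ge C_1n$. We finish as in the proof of Theorem \ref{thm-main}.
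\end{proof}

We do not know whether the exponent $\frac12$ is optimal for the cube.

\section{Maximal operators with exponential kernels}\label{sec5}

Let $K\subset\RR^d$ be a symmetric convex body and let $\|\cdot\|_K$ be its norm. Consider the probability densities
$$ \psi(x)=\frac{d^d}{d!\,|K|}\,e^{-d\|x\|_K},\qquad\psi_u(x)=e^{-du}\,\psi(e^{-u}x). $$
Let $\widetilde\Theta_0(K)$ be the weak type $(1,1)$ constant of the operator $f\mapsto\sup_{0\le u\le\log2}\psi_u*|f|$. For these kernels a multiplicative inequality gives an upper bound of order $\sqrt d$, and Theorem \ref{thm-main} shows that it is nearly attained.

\begin{proposition}\label{prop-smooth}
For every $\epsilon>0$ and $d\ge2$,
$$ c_\epsilon\,\frac{\sqrt d}{(\log d)^{2+\epsilon}}\le\sup_K\widetilde\Theta_0(K)\le1+\sqrt d\,\log2 . $$
\end{proposition}

\begin{proof}
Since $d!\le e\sqrt d\,(d/e)^d$, we have $\one_K/|K|\le e\sqrt d\,\psi$. Hence $\Theta_0(K)\le e\sqrt d\,\widetilde\Theta_0(K)$, and the lower bound follows from Theorem \ref{thm-main}.

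For the upper bound, let $f\ge0$ with $\|f\|_1=1$, and put $v_u=(\psi_u*f)^{1/2}$. Integrating $\partial_u(v_u^2)$ gives the pointwise inequality
\begin{equation}\label{supv}
\sup_{0\le u\le\log2}v_u^2\le v_0^2+2\left(\int_0^{\log2}v_u^2\,du\right)^{1/2}\left(\int_0^{\log2}|\partial_uv_u|^2\,du\right)^{1/2}.
\end{equation}
By the Cauchy-Schwarz inequality,
$$ 4\,|\partial_uv_u|^2=\frac{|(\partial_u\psi_u)*f|^2}{\psi_u*f}\le\frac{|\partial_u\psi_u|^2}{\psi_u}*f . $$
We have $\partial_u\psi_u=(d\,e^{-u}\|x\|_K-d)\,\psi_u$. Under the density $\psi_u$, the variable $d\,e^{-u}\|x\|_K$ has a Gamma distribution with mean and variance $d$. Therefore $4\|\partial_uv_u\|_2^2\le d$, while $\|v_u\|_2=1$. Integrating \eqref{supv} over $\RR^d$ and using the Cauchy-Schwarz inequality once more, we see that the maximal function has $L^1$ norm at most $1+\sqrt d\,\log2$.
\end{proof}

\section{Appendix: decay of the Fourier coefficients}\label{app}

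The estimate used in the proof of Theorem \ref{thm-main} follows from standard properties of Gevrey classes, see e.g. \cite{Rod}. We give a direct proof because we need it uniformly in $u$. Let $\alpha\ge1$ be an integer, let $s=1+\frac1\alpha$ and $\delta>0$. Let $\varphi=e^{-V}$ and $\ell_u$ be given by \eqref{defV} and \eqref{defl}.

\begin{proposition}\label{prop-app}
Let $[a,b]\subset(0,\log2]$. There are constants $\theta,C>0$ such that for every $u\in[a,b]$ there is a real, even and smooth function $g_u$ on $\TT$ with $g_u=\ell_u$ on $J$ and
$$ |\hat g_u(j)|\le Ce^{-2\theta|j|^{1/s}},\qquad j\in\ZZ . $$
\end{proposition}

\begin{proof}
We say that a family of smooth functions on $\RR$ is \emph{bounded in $G^s$} if there is $A\ge1$ such that every member $g$ satisfies
\begin{equation}\label{gevrey}
\|g^{(k)}\|_\infty\le A^{k+1}k^{sk},\qquad k\ge0,
\end{equation}
with the convention $0^0=1$.

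We start with $\varphi$. Let $y\in J$ and $t=1-4y^2$. If $\zeta\in\mathbb C$ and $|\zeta-y|\le\gamma t$ with $\gamma\le1$, then $|(1-4\zeta^2)-t|\le8\gamma t$. For $\gamma$ small enough, depending only on $\alpha$, it follows that $\operatorname{Re}\,(1-4\zeta^2)^{-\alpha}\ge\frac12t^{-\alpha}$ on this disc. Cauchy's estimate gives
$$ |\varphi^{(k)}(y)|\le C\,k!\,(\gamma t)^{-k}\,e^{-\delta t^{-\alpha}/2}. $$
The right side tends to $0$ at the endpoints of $J$. Moreover $t^{-k}e^{-\delta t^{-\alpha}/2}\le(\frac{2k}{\alpha\delta})^{k/\alpha}$ for all $t>0$. So $\varphi$ satisfies \eqref{gevrey}.

Next we have $\ell_u=\log q_u$, where $q_u(y)=e^{-u}\sum_{l\in\ZZ}\varphi(y+le^{-u})$. For each $y$, at most two of the points $y+le^{-u}$ lie in $J$. Hence the family $(q_u)_{u\in[a,b]}$ is bounded in $G^s$. By positivity, periodicity and compactness, $q_u\ge c>0$ on $\RR$ for all $u\in[a,b]$.

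Fix $y\in\RR$ and $k\ge1$, and let $P(\zeta)=\sum_{j=0}^kq_u^{(j)}(y)\,\zeta^j/j!$. By \eqref{gevrey} and $j!\ge(j/e)^j$, the coefficient of $\zeta^j$ is at most $A(eAk^{s-1})^j$ in absolute value. So there is $\gamma'>0$, independent of $u$, $y$ and $k$, such that
$$ |P(\zeta)-q_u(y)|\le\frac c2\qquad\text{for }|\zeta|\le\gamma'k^{1-s}. $$
On this disc, $\log(P(\zeta)/q_u(y))$ is holomorphic and bounded by $1$. Its $k$-th derivative at $0$ is $\ell_u^{(k)}(y)$. Cauchy's estimate gives $|\ell_u^{(k)}(y)|\le k!\,(k^{s-1}/\gamma')^k$. As $\ell_u$ itself is uniformly bounded, the family $(\ell_u)$ is bounded in $G^s$.

Finally let $\chi=\varphi*\one_{[-1,1]}$. This function is even, equals $1$ on $J$, vanishes outside $[-\frac32,\frac32]$, and satisfies \eqref{gevrey}. By the Leibniz rule, the functions $g_u=\chi\ell_u$ form a bounded family in $G^s$. They are supported in $(-\pi,\pi)$, so they define smooth even functions on $\TT$. Integrating by parts $k$ times, we obtain
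$$ |\hat g_u(j)|\le A\left(\frac{Ak^s}{|j|}\right)^k,\qquad j\ne0 . $$
With $k=\lfloor(|j|/(eA))^{1/s}\rfloor$ the right side is at most $Ae^{-k}$. This proves the proposition with $2\theta=(eA)^{-1/s}$ and $C=eA$.
\end{proof}

\end{document}
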